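\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}^d}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\lessapprox}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

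\begin{document}
\title{Large data scattering for the defocusing Klein-Gordon equation
below the mass-critical power}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}\ We study the defocusing Klein-Gordon equation with
nonlinearity $|u|^{p-1}u$ in space dimensions $d\ge5$. For $p$ in an interval
below the mass-critical power $1+4/d$, depending only on $d$, we prove that
every solution with smooth compactly supported data scatters in the energy
space. Neither smallness nor symmetry is assumed.

\section{Introduction}

This paper deals with the equation
\begin{equation}\label{NLKG}
 (\Box+1)u+F(u)=0,\qquad F(u)=|u|^{p-1}u,\qquad (t,x)\in\R\times\R^d,
\end{equation}
under the initial condition
\begin{equation}\label{data}
 u(0)=u_0\in C_0^\infty(\R^d),\qquad \pa_tu(0)=u_1\in C_0^\infty(\R^d).
\end{equation}
Here $\Box=\pa_t^2-\Delta$, $u$ is real-valued, and $1<p<1+4/d$.
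The solution is global \cite{GV2}, and its energy
$$
 E=\int e\,dx,\qquad
 e=\tfrac12\big(u_t^2+|\nabla u|^2+u^2\big)+\tfrac1{p+1}|u|^{p+1},
$$
is conserved. The question is whether $u$ approaches a free wave, that is,
a solution of $(\Box+1)f=0$. This fails for $p\le1+2/d$ (see \cite{Gl}), and
it is expected for all larger $p$.

For small data much is known. After the work of Strauss \cite{St}, Hayashi and
Naumkin \cite{HN1}, \cite{HN2} constructed the scattering operator near the
origin of a weighted space for $p>1+2/d$ if $d\le2$, and for $p>1+4/(d+2)$ if
$d\ge3$. Sasaki \cite{Sa} has recently reached $p>5/3$ for $d=3$.

For large data, the theory began with Morawetz and Strauss \cite{MS}.
Scattering for energy-subcritical $p>1+4/d$ is due to Brenner \cite{Br} and
Ginibre and Velo \cite{GV3} for $d\ge3$, and to Nakanishi \cite{Na} for
$d\le2$. The mass-critical power $p=1+4/d$ was treated by Killip, Stovall and
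Visan \cite{KSV} for $d=2$ and by Cheng, Guo and Masaki \cite{CGM} for
$d\ge3$. We have found no result in the literature which gives scattering for
arbitrary data \eqref{data} with a fixed $p<1+4/d$.

For the Schr\"odinger equation the corresponding problem was solved in 1984 by
Tsutsumi and Yajima \cite{TY}; see also \cite{BGTV}. Their proof rests on the
pseudo-conformal law \cite{GV1}, which has no exact analogue for \eqref{NLKG}.
The energy on the hyperboloids $t^2-|x|^2=\tau^2$ does decrease, but it
contains the rest mass, which does not decay. To extract a decay rate one has
to subtract the particle number, and \eqref{NLKG} does not conserve that
quantity. Our purpose is to show that the particle number is nevertheless
conserved accurately enough, for solutions of any size, when $d\ge5$ and $p$ is
not far below $1+4/d$.

\section{Main Results}

Throughout the paper we write
$$
 p=1+\frac4d-\eps,\qquad q=p+1,\qquad q'=\frac qp,\qquad
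 \gamma=\frac{d(p-1)}2 .
$$
For $d\ge5$ and small $\eps>0$ we have $1<p<2$ and $1<\gamma<2$.

\begin{thm}\label{thm1}
For each $d\ge5$ there exists $\eps_d>0$ with the following property.
If $0<\eps<\eps_d$, then every solution of \eqref{NLKG}--\eqref{data}
belongs to $L^{p+1}(\R^{1+d})$.
\end{thm}

\begin{thm}\label{thm2}
Let $d\ge5$ and $0<\eps<\eps_d$. For every solution of
\eqref{NLKG}--\eqref{data} there are free waves $u_\pm$ of finite energy
such that
$$
 \lim_{t\to\pm\infty}\big(\|u(t)-u_\pm(t)\|_{H^1}
 +\|\pa_tu(t)-\pa_tu_\pm(t)\|_{L^2}\big)=0 .
$$
\end{thm}

\begin{rmk}
The number $\eps_d$ does not depend on the data, and scattering at $p=1+4/d$
is not used in the proof. However, $\eps_d$ is small and we do not compute it.
We do not reach the whole range $p>1+2/d$, nor the dimensions $d\le4$, where
the sign condition \eqref{sign} below fails.
\end{rmk}

In Section~\ref{sec3} we pass to hyperbolic coordinates, as in \cite{Kl} and
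\cite{De}, and state the almost conservation of the particle number as
Proposition~\ref{main}. Section~\ref{sec4} contains local estimates. Among
them are an interaction Morawetz inequality, in the spirit of \cite{CKSTT},
and an application of a weighted restriction theorem of Carbery, Iliopoulou
and Wang \cite{CIW}. Proposition~\ref{main} is proved in Section~\ref{sec5}.
The main point there is that the derivative of $u$ transversal to a suitable
local velocity field obeys linear estimates over long times. This plays a role
similar to that of the long-time Strichartz estimate of Dodson \cite{Do}.
The theorems are deduced in Section~\ref{sec6}.

The letters $C$ and $c$ stand for large and small positive constants.
\emph{In exponents they depend only on $d$.} Other constants, including those
implied by $\ls$, may depend on $u$ and on all fixed exponents. The number
$\eps$ is chosen after all the other exponents.

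\section{Reduction of the Problem}\label{sec3}

By the Strichartz estimate for the linearized equation,
$\pa u=(\pa_tu,\nabla u)$ belongs to $L^q_{\rm loc}$. Hence the local
conservation laws used below are justified by mollification.

It is enough to consider $t\to+\infty$. We translate the initial time to some
$t_*\ge2$ so that $|x|\le t-1$ on $\supp u$ for $t\ge t_*$. We then multiply
$u$ by a cutoff in $t$ which vanishes for $t\le t_*$ and equals $1$ for
$t\ge t_*+1$. This adds a compactly supported $L^1$ source to \eqref{NLKG}.
The flux of $E$ through a spacelike hyperplane controls the integral of $u^2$
over it. Therefore
\begin{equation}\label{mass}
 \sup_t\|u(t)\|_{L^2}\ls1\qquad\text{uniformly in all Lorentz frames.}
\end{equation}

Write $(t,x)=\tau z$ with $z\in\Hyp$, the unit hyperboloid, and let $|z|$ be
the distance from $(1,0)$. The function $v=\tau^{d/2}u$ satisfies
$$
 v''+v+L_\tau v+\tau^{-\gamma}F(v)=0,\qquad
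 L_\tau=\tau^{-2}\Big(-\Delta_{\Hyp}-\frac{d(d-2)}4\Big),
$$
for large $\tau$. Since $-\Delta_{\Hyp}\ge(d-1)^2/4$, the operator $L_\tau$ is
comparable to $-\tau^{-2}\Delta_{\Hyp}$. We use $\|\cdot\|$ and
$\jb{\cdot,\cdot}$ for $L^2(\Hyp)$. The Gagliardo-Nirenberg inequality reads
\begin{equation}\label{GN}
 \tau^{-\gamma}\|\phi\|_{L^q}^q\ls\|\phi\|^{q-\gamma}\|L_\tau^{1/2}\phi\|^\gamma .
\end{equation}
Put
$$
 K=\tfrac12\jb{L_\tau v,v},\qquad V=\tfrac1q\tau^{-\gamma}\|v\|_{L^q}^q,\qquad
 \cE=\tfrac12(\|v'\|^2+\|v\|^2)+K+V .
$$
Then we have the following form of the Morawetz estimate of \cite{Na}:
\begin{equation}\label{mono}
 \cE'=-(2K+\gamma V)/\tau .
\end{equation}

Let $h$ be smooth, odd and nondecreasing, with $h(\omega)=1$ for
$\omega\ge1/4$. Let $h_1\in C_0^\infty(-\frac12,\frac12)$ equal $1$ near $0$.
With $D_\tau=-i\pa_\tau$, we set
$$
 J=-ih(D_\tau),\qquad g=Jv'-v,\qquad \alpha=2e^{-i\tau}h_1(D_\tau-1)v .
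$$
Thus $J\cos=\sin$, and the kernel of $J$ decreases rapidly. Define the
particle number $\cN$ and the energy $Q$ without rest mass by
$$
 \cN=\tfrac12\big(\jb{v,Jv'}-\jb{v',Jv}\big),\qquad Q=K+V+\tfrac12\|g\|^2 .
$$
For large $T$ let
$$
 P(T)=\frac1T+\sup_{T/4\le\tau\le4T}\int_\tau^{\tau+1}Q,\qquad
 V_*(T)=\sup_{T/4\le\tau\le4T}\int_\tau^{\tau+1}V .
$$
From now on $P$ is any number with $P(T)\le P\ls1$. We write
$Ju=\tau^{-d/2}Jv$ and
$$
 \nu(\chi)=\iint\chi\,F(u)\,Ju\,dx\,dt .
$$
Finally, $\phi_\ell=\ell^{-1}\phi_1(\cdot/\ell)$ is an even nonnegative
mollifier, with $\phi_1$ supported in $[-1,1]$ and positive on
$[-\frac12,\frac12]$.

\begin{lem}\label{lemN}
Let $2\le\ell\le T^{1/4}$, fix $n\ge2$, and put
$\delta=P^{1/2}(V_*^{p/q}+T^{-1})+\ell^{-n}$.
\begin{itemize}
\item[\rm(a)] $\phi_\ell*(\cE-\cN-Q)=O(\delta)$ on $[T/2,3T]$.
\item[\rm(b)] If $\chi=\phi_\ell*1_I$ for an interval $I\subset[T/2,3T]$, then
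 $\int\chi\,\cN'd\tau=\nu(\chi)+O(\delta)$.
\item[\rm(c)] If $\zeta=\zeta_0(\tau/T)$ with $\zeta_0\in C_0^\infty(1,2)$, then
$$
 \frac1T\int\zeta^2\big(\tfrac12\|g\|^2-K+c\|L_\tau^{1/2}\alpha\|^2\big)d\tau
 \le C\delta .
$$
\end{itemize}
\end{lem}

\begin{proof}
Let $v_0=h_0(D_\tau)v$ with any $h_0\in C_0^\infty(-1,1)$. We freeze $L_\tau$
at a given time and invert $1-D_\tau^2+L_\tau$ on $\supp h_0$. By \eqref{GN}
and duality,
\begin{equation}\label{low}
 \|(1+L_\tau)^{1/2}v_0(\tau)\|\ls V_*^{p/q}+T^{-1}.
\end{equation}

(a) Consider the coefficient of $\hat v(\omega)\overline{\hat v(\omega')}$ in
$\frac12(\|v'\|^2+\|v\|^2)-\cN$. If $\omega,\omega'$ have the same sign and
modulus at least $1/4$, it is $\frac12(|\omega|-1)(|\omega'|-1)$, as for
$\frac12\|g\|^2$. Up to $O(\ell^{-n})$, convolution with $\phi_\ell$ retains
only $|\omega-\omega'|\le1/8$. The difference is thus quadratic in functions
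$v_0$, and \eqref{low} applies.

(b) With $G=L_\tau v+\tau^{-\gamma}F(v)$, we have
$\int\chi\,\cN'=\frac12\int\jb{G,\chi Jv+J(\chi v)}+O(T^{-n})$.
The nonlinear part of $G$ gives $\nu(\chi)$ and a term with $[J,\chi]v$.
The kernel of this commutator has total integral $O(1)$, and up to
$O(\ell^{-n})$ it acts only on a function $v_0$. For the linear part we use
that the kernel $j$ of $J$ is odd, and expand $\tau^{-2}-\tau'^{-2}$ in
$\tau-\tau'$. The result is
$-\int\chi\tau^{-1}\jb{L_\tau v,(\tau j)*v}+O(P/T)$, and $(\tau j)*v$ is of
the type $v_0$. All these errors are $O(\delta)$.

(c) Let $a(\omega)=(\omega h-1)/(\omega h+1)$, and write $a=a(D_\tau)$. Moving
$D_\tau h(D_\tau)+1$ across $\zeta^2$ and using \eqref{low}, we get
$\int\zeta^2\|g\|^2=\int\zeta^2\jb{G,av}+O(T\delta)$.
Since $av=(D_\tau h+1)^{-1}g$, we have $\|av\|\ls P^{1/2}$ pointwise in
$\tau$. By \eqref{GN}, the averages of $\tau^{-\gamma}\|av\|_{L^q}^q$ over unit
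intervals are $O(P^{q/2})$. So the nonlinear part of $G$ contributes
$O(T\delta)$. The linear part is $\int\jb{y,ay}+O(P)$ with
$y=\zeta L_\tau^{1/2}v$. Now use $a(\omega)\le1-c|h_1(\omega-1)|^2$ and
Plancherel's theorem.
\end{proof}

The following a priori estimate is the core of the paper.

\begin{prop}\label{main}
Let $\nu_*$ be the supremum of $|\nu(\phi_\ell*1_I)|$ over intervals
$I\subset[T/2,3T]$. There are $c_0>2\eta>0$, depending only on $d$, such that
the following holds for $\eps<\eps_d$.
\begin{itemize}
\item[\rm(i)] For fixed $\ell$, we have $\nu_*\to0$ and $V_*\to0$ as $T\to\infty$.
\item[\rm(ii)] If $P$ is small enough and $\ell=P^{-\eta}$, then
 $\nu_*\ls P^{1+c_0}$.
\end{itemize}
\end{prop}

We localize the proposition by Lorentz invariance. Fix a fine net in $\Hyp$;
each of its points defines a rest frame. A \emph{patch} $\cD$ is a Euclidean
ball of radius $cT$, centered at a point $(T',0)$ of one of these frames.
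Since $e^{|z|}\le2\tau$ on $\supp u$, the region of integration in $\nu$ is
covered by $O(T^{d-1})$ patches with bounded overlap. We take a partition of
unity $\chi_\cD$, smooth at scale $T$ and supported in much smaller concentric
balls. We may assume $|x/t|\le1/10$ and $T/4\le\tau\le4T$ on $10\cD$.

In the frame of $\cD$, put $\nabla_b=\nabla+b\,\pa_t$ for $b\in\R^d$, and
$$
 \pi=|\nabla_{x/t}u|^2+|u|^q,\qquad m=\frac1T\int_{10\cD}e+T^{-d},\qquad
 \bar P=\frac1T\int_{2\cD}\pi+mP .
$$
The energy fluxes in $2\cD$ through time slices, hyperboloids and light cones
are $O(m)$. Since $\nabla_{x/t}$ is tangent to the hyperboloids, we have
\begin{equation}\label{patch}
 \sum_\cD m\ls1,\qquad \sum_\cD\bar P\ls P,\qquad
 \int_{B(X,r)\cap2\cD}\pi\ls rP\quad(r\ge1).
\end{equation}
Here $B(X,r)$ is a Euclidean ball in space-time.

\section{Local Estimates}\label{sec4}

We work in one patch, and all balls lie well inside it. Except in
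Lemma~\ref{lemFar}, $u$ is cut off smoothly to $2\cD$ whenever a Fourier
multiplier or another nonlocal quantity of this section is formed.

Most estimates involve a large parameter $s$, and take place in a ball whose
radius $R$ is at most a fixed power of $s$. Thus $R^\eps+\log R\ls s$. A term
which is $O(s^{-n})$ for every $n$ is called \emph{negligible}. For example,
an operator with rapidly decreasing kernel acts within distance $s$, up to
negligible terms. We omit such terms. They are dominated by the additive
terms included in $m$ and in \eqref{theta} below.

We denote by $\Pi_N$ and $S_N$, $N\ge1$, the inhomogeneous dyadic projections
in space and in space-time. Let $\cR$ be the retarded inverse of $\Box+1$, let
$f[t]=(f(t),\pa_tf(t))$, and let $\cH=H^{1/2}\times H^{-1/2}$. We use the
dispersive estimates
\begin{equation}\label{disp}
 \|\Pi_Ne^{it\jb\nabla}\|_{L^1\to L^\infty}\ls N^{\frac{d+2}2}|t|^{-\frac d2},
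 \qquad
 \|\Pi_{\le N}e^{it\jb\nabla}\|_{L^{2/p}\to L^\infty}\ls N^C|t|^{-\gamma},
\end{equation}
and the Strichartz estimates (see \cite{Br}, \cite{KT}). For free waves these
give $\|f\|_{L^{2+4/d}}\ls\|f\|_\cH$ and
$\|\Pi_{\le N}f\|_{L^2L^{2d/(d-2)}}\ls N\|f\|_\cH$. On a time interval of
length $R\ge1$, they give by H\"older's inequality in time
\begin{equation}\label{Str}
 \|w\|_{L^q}+\sup_t\|w[t]\|_\cH\ls
 R^{C\eps}\big(\|w[t_0]\|_\cH+\|(\Box+1)w\|_{L^{q'}+L^1L^2}\big).
\end{equation}
We also quote Theorem~1.2 of \cite{CIW}. Let $d\sigma$ be the measure on a
strictly convex compact $C^2$ piece of hypersurface in $\R^{1+d}$ with
nonvanishing Gaussian curvature. For every $\eps>0$, $R\ge1$ and weight
$w\ge0$,
\begin{equation}\label{CIW}
 \int_{B(0,R)}|\widehat{\phi\,d\sigma}|^2w\le C_\eps R^\eps
 \sup_{\mathbb T}\Big(\int_{\mathbb T}w^{\frac{d+2}2}\Big)^{\frac2{d+2}}
 \int|\phi|^2d\sigma,
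\end{equation}
where $\mathbb T$ runs over tubes of length $R$ and radius $R^{1/2}$.

\subsection*{Interaction Morawetz inequality and local rest frames}

Put $\varpi=(\frac12-\frac1q)|u|^q$ and $e_1=|\pa u|^2+\varpi$. Let
$\tilde u$ be either $u$ or a free wave; in the second case $\tilde\varpi=0$.
Suppose that $u$ and $\tilde u$ have energies $O(m)$ and $O(\tilde m)$ on the
time slices of a ball of radius $4R$. Let $\chi$ be a cutoff adapted to the
concentric ball of radius $R$. With Euclidean norms, set
$$
 I_r=\frac1{r^2}\iint_{|X-X'|\le r}\chi(X)^2
 \big(|\pa u\wedge\pa\tilde u|^2+\varpi\tilde e_1+e_1\tilde\varpi\big)dX\,dX',
$$
where quantities with a tilde are evaluated at $X'$ and the others at $X$.

\begin{lem}\label{lemMor}
For $C\le r\le r_*\le R$, we have
$I_r\ls I_{r_*}+(r_*/R+r^{-2}+R/r_*^3)\,m\tilde m$.
In particular $I_r\ls m\tilde m$.
\end{lem}

\begin{proof}
We may assume $r\le r_*/4$. Let $\mathsf g={\rm diag}(-1,1,\dots,1)$, and
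raise indices with it. The tensor $\mathsf S+\mathsf N$ is divergence free,
where
$$
 \mathsf S^{\mu\nu}=\pa^\mu u\,\pa^\nu u+\mathsf g^{\mu\nu}\varpi,\qquad
 \mathsf N^{\mu\nu}=-\tfrac14\pa^\mu\pa^\nu u^2 .
$$
Let $\Phi$ be $\log|Y|$ mollified at scale $r$, where $Y=X-X'$. Put
$\Psi=\chi(X)^2\zeta(Y/r_*)(\Phi-\log r_*)$, with $\zeta\ge0$ supported in the
unit ball and equal to $1$ on half of it. Using Euclidean traces and products,
define
$$
 [\mathsf S,\tilde{\mathsf S}]=\iint
 \tr\tilde{\mathsf S}\;\mathsf S:\pa_X^2\Psi
 +2\,\mathsf S\tilde{\mathsf S}:\pa_X\pa_{X'}\Psi
 +\tr\mathsf S\;\tilde{\mathsf S}:\pa_{X'}^2\Psi .
$$
The last two terms vanish if the second tensor is divergence free, and the
first two vanish if the first tensor is. Expanding
$[\mathsf S+\mathsf N,\tilde{\mathsf S}+\tilde{\mathsf N}]=0$ and integrating
by parts, we obtain
\begin{equation}\label{ident}
 [\mathsf S,\tilde{\mathsf S}]
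 -\frac14\iint\big(u^2\tr\tilde{\mathsf S}\;\Box_X^2\Psi
 +\tilde u^2\tr\mathsf S\;\Box_{X'}^2\Psi\big)
 =O\Big(\iint u^2\tilde u^2|\pa^6\Psi|\Big).
\end{equation}

First take the terms in which all derivatives fall on $\Phi$. Let $\mathsf P$
be the orthogonal projection onto $Y^\perp$. For $\log|Y|$, the integrand of
$[\mathsf S,\tilde{\mathsf S}]$ is $2|Y|^{-2}$ times
$$
 \tr(\mathsf{PS})\tr(\mathsf P\tilde{\mathsf S})
 -\tr(\mathsf{PSP}\tilde{\mathsf S}).
$$
For the pair $(U\otimes U,\tilde U\otimes\tilde U)$ this equals
$|\mathsf PU\wedge\mathsf P\tilde U|^2$. For $(\mathsf g,U\otimes U)$ it is at
least $(d-3)|\mathsf PU|^2$, and for $(\mathsf g,\mathsf g)$ it is at least
$(d-1)(d-4)$. Mollification averages over an open set of directions when
$|Y|\le r$, so these terms contribute at least $cI_r$. Next, with
$y=Y_0^2/|Y|^2$, a direct computation gives
\begin{equation}\label{sign}
 -|Y|^4\,\Box^2\log|Y|=2(d-1)(d-7)+24+32(d-7)y+192y^2>0
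\end{equation}
for $d\ge5$. Hence $-\Box^2\Phi\sim(r+|Y|)^{-4}$. Moreover $\tr\mathsf S\ge0$
and $\tr\tilde{\mathsf S}\ge\tilde u^2+\frac12\Box\tilde u^2$. Since
$|\pa^6\Phi|\ls(r+|Y|)^{-6}$, the second term of \eqref{ident} absorbs the
right-hand side when $r\ge C$.

It remains to bound the terms with differentiated cutoffs. For the pair
$(U\otimes U,\tilde U\otimes\tilde U)$ the integrand of the bracket is
$\sum_\mu(\tilde U_\mu U\cdot\pa_X+U_\mu\tilde U\cdot\pa_{X'})^2\Psi$. So each
derivative falling on a function of $Y$ gains a factor $|U\wedge\tilde U|$.
The terms with derivatives on $\zeta$ but not on $\chi$ are therefore
$O(I_{r_*}+Rr_*^{-3}m\tilde m)$. By the Cauchy-Schwarz inequality, the terms
of the bracket with one derivative on $\chi^2$ are bounded by
$\sum(\rho\,m\tilde m\,I_\rho/R)^{1/2}$, summed over dyadic $\rho\in[r,r_*]$.
Those with two derivatives on $\chi^2$ are $O(m\tilde mr_*/R)$. The remaining
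terms have kernels $O(R^{-1}(r+|Y|)^{-3})$ and are $O(r^{-2}m\tilde m)$.
We apply this at every scale in $[r,r_*]$ and absorb $\sup I_\rho$.
The last assertion follows from $I_R\ls m\tilde m$.
\end{proof}

The energy-momentum tensor has the components
\begin{gather*}
 \Theta^{00}=e=u_t^2-\mathcal L,\qquad \Theta^{0i}=-u_t\pa_iu,\qquad
 \Theta^{ik}=\pa_iu\,\pa_ku+\delta_{ik}\mathcal L,\\
 \mathcal L=\tfrac12(u_t^2-|\nabla u|^2-u^2)-\tfrac1q|u|^q
 =\tfrac14\Box u^2+\varpi .
\end{gather*}
Let $0\le\phi\in C_0^\infty(B(0,2))$ equal $1$ on $B(0,1)$, and put
$\jb f_r(X)=r^{-1}\int\phi(\frac{X'-X}r)f(X')dX'$. We define a local velocity
and a local rest mass by
$$
 b_r=-\jb{u_t\nabla u}_r/\jb e_r,\qquad M_r=\jb e_r(1-|b_r|^2)^{1/2},
$$
and the energy relative to a velocity $b$ by
\begin{equation}\label{theta}
 \theta_r(X,b)=\frac1r\int_{B(X,10r)}\big(|\nabla_bu|^2+|u|^q+r^{-2}e\big)
 +r^{-10d}.
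\end{equation}
We abbreviate $\theta_r(X)=\theta_r(X,b_r(X))$. For constant $b$ we have
\begin{equation}\label{flux}
\begin{gathered}
 \Theta^{0i}-b_i\Theta^{00}=-u_t(\nabla_bu)_i+b_i\mathcal L,\\
 \Theta^{ik}-b_i\Theta^{0k}-b_k\Theta^{0i}+b_ib_k\Theta^{00}
 =(\nabla_bu)_i(\nabla_bu)_k+(\delta_{ik}-b_ib_k)\mathcal L .
\end{gathered}
\end{equation}

\begin{lem}\label{lemFrame}
{\rm(a)} $M_r\ge\frac12\jb{u^2}_r$. If $r'\ge16r$ and $|X-X'|\le r'/4$, then
$M_{r'}(X')\ge cM_r(X)$.

{\rm(b)} Let $\mu$ be small, $r\ge\mu^{-C}$ and $M_r(X)\ge\mu$. Then
$1-|b_r|\gtrsim\mu^2$ and $\jb{u_t^2}_r\gtrsim\mu$ at $X$, and for
$|b|\le\mu^{-1}$,
$$
 |b-b_r(X)|^2+\theta_r(X)+r^{-2}\ls
 \frac{\mu^{-C}}r\int_{B(X,10r)}\big(|\nabla_bu|^2+|u|^q\big).
$$

{\rm(c)} For any $r$-separated set of points as in {\rm(b)},
$$
 \sum\theta_r(X)\ls\mu^{-C}\min\big(m,\ P^{1/2}+r/T\big).
$$
\end{lem}

\begin{proof}
(a) The first claim follows from $e-|u_t\nabla u|\ge u^2/2$. Apply the local
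energy inequality to every causal translation. It shows that
$\jb{\Theta^{0\cdot}}_{r'}(X')-c\jb{\Theta^{0\cdot}}_r(X)$ is a future causal
vector. The second claim is then the reversed triangle inequality.

(b) The bound on $1-|b_r|$ is immediate, and
$\jb{u_t^2}_r=\jb{e+\mathcal L}_r\ge\mu-Cr^{-2}$. Let $\vartheta$ be $r^{-1}$
times the integral in the statement. Since
$|\jb{\mathcal L}_r|\ls\vartheta+r^{-2}$, \eqref{flux} gives
$|b-b_r|^2\ls\mu^{-C}(\vartheta+r^{-2})$. So it remains to show
$r^{-2}\ls\mu^{-C}\vartheta$, and we may assume $\vartheta\le\mu^C$. Then
$$
 \jb{u^2}_r=\jb{u_t^2-|\nabla u|^2}_r+O(\vartheta+r^{-2})
 =(1-|b_r|^2)\jb{u_t^2}_r+O(\mu^4)\gtrsim\mu^3 .
$$
H\"older's inequality yields $\vartheta\gtrsim\mu^Cr^{-\gamma}\ge\mu^Cr^{-2}$.

(c) On $B=B(X,10r)$ we have the Lagrange identity
$$
 \int_Bu_t^2\cdot\min_b\int_B|\nabla_bu|^2
 =\frac12\iint_{B\times B}|u_t\nabla\tilde u-\tilde u_t\nabla u|^2,
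 \qquad\tilde u=u,
$$
and the minimizer is $O(\mu^{-1/2})$. By (b), the sum is
$O(\mu^{-C}I_{20r})$ with $R\sim T$. This gives the first bound. For the
second, take $r_*=20r+TP^{1/2}$, which we may assume to be at most $R$. For
$|b|\le1$,
$$
 |\pa u\wedge\pa\tilde u|\ls|\nabla_bu||\pa\tilde u|+|\pa u||\nabla_b\tilde u|.
$$
With $b=x/t$ and \eqref{patch}, this gives $I_{r_*}\ls TP/r_*+r_*/T$. By (b),
$r^{-2}\ls\mu^{-C}(P+r^2/T^2)$. Finally $T/r_*^3\le P^{1/2}$, since $P\ge1/T$.
\end{proof}

\subsection*{Comparison with plane waves}

Let $j$ run over the unit lattice cubes of $\R^{1+d}$, identified with their
centers. We write $\|f\|_j=\|f\|_{L^q(j)}$ and
$\|f\|_{j,s}=\|f\|_{L^q(B(j,s))}$, and set
$$
 A_j=\sup_i\jb{i-j}^{-100d}\|u\|_i,\qquad W_j=A_j^{p-1},\qquad
 \|f\|_{\cY(\Omega)}^2=\sum_{j\in\Omega}W_j\|f\|_j^2 .
$$
The weights change by at most a factor $s^C$ over distances $O(s)$. By
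Sobolev's inequality,
\begin{equation}\label{Sob}
 \|f\|_j\ls\|f\|_{L^2(j)}^c\|f\|_{H^1(j)}^{1-c}.
\end{equation}
In particular $\sum A_j^2\ls m$ on every layer of cubes at a fixed time.
By \eqref{patch}, $\sup A_j\ls P^{1/q}$. With $D=-i\pa$, put
$$
 D_b=\nabla_b\jb D^{-1},\qquad
 \beta_i=\beta_i(j)=\|D_b^iu\|_{j,10s}+A_j^p\quad(i=1,2).
$$

\begin{lem}\label{lemPW}
Assume $1-|b|\ge1/s$.

{\rm(a)} If $\chi$ is supported in $B(j,s)$ and $|\pa^k\chi|\ls s^{-k}$ for all
$k$, then
$$
 |\nu(\chi)|\ls s^C\min\big(W_j\beta_1^2,\ W_j\beta_1\beta_2+\beta_1^q\big).
$$

{\rm(b)} Let $\Omega'$ be the $r$-neighborhood of a set $\Omega$ of cubes,
where $r\ge s^2$ and $\#\Omega'\le r^{3d}$. If $A_j\le a\le s^{-C}$ on
$\Omega'$, then
$$
 \sum_\Omega A_j^{3p-1}\ls a^c\sum_{\Omega'}
 \big(W_j\|D_bu\|_{j,10s}^2+r^{-2}A_j^q\big)+r^{-20d}.
$$
Here $b$ may depend on $j$.

{\rm(c)} Let $|b|\le1/2$, let $P$ be small, and let $\Lambda\ge10$ be at most
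a fixed power of $s$. Then
$$
 \|S_{>\Lambda}u\|_j\ls s^C\beta_1,\qquad
 \|D_bS_{\le\Lambda}F(u)\|_{L^{q'}(j)}\ls s^CW_j\|D_bu\|_{j,s}.
$$
\end{lem}

\begin{proof}
Let $(\vartheta,y)$ be the coordinates of the frame moving with velocity $b$.
Thus $\vartheta=(t-b\cdot x)(1-|b|^2)^{-1/2}$, and the components of
$\nabla_b$ span those of $\nabla_y$. Let $\mathcal U_1\subset\mathcal U_2$ be
the spaces of free waves $\re(ae^{i\vartheta})$ with $a$ constant, and with
$a$ affine in $y$. Let $d_i$ be the distance from $u$ to $\mathcal U_i$ in
$L^q(B(j,5s))$. We claim that
\begin{equation}\label{dist}
 d_i\ls s^C\beta_i .
\end{equation}
In the frequency variable $k=(\omega,\xi)$, choose a smooth partition
$1=a_0+a_1+a_2$ with $|k|\ls s^2$ on $\supp a_0$ and $|k|\ge s^2$ on the other
supports, such that
\begin{equation}\label{part}
 |\xi+b\omega|\gtrsim|k|/s\ \text{ on }\supp a_1,\qquad
 |\omega^2-\jb\xi^2|\gtrsim|k|^2/s\ \text{ on }\supp a_2 .
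\end{equation}
By Mikhlin's theorem, the equation and the embedding $W^{2,q'}\subset L^q$,
both $a_1(D)u$ and $a_2(D)u$ are $O(s^C\beta_i)$ in $L^q(B(j,5s))$. For
$u_*=a_0(D)u$, the functions $\nabla_y^iu_*$ and $(\Box+1)u_*$ are
$O(s^C\beta_i)$ pointwise, together with their first derivatives. Up to these
errors, the vector $(\nabla_y^lu_*,\nabla_y^l\pa_\vartheta u_*)_{l<i}$ solves
the same total differential system as for the elements of $\mathcal U_i$. The
solutions of this system grow at most linearly. Integration along segments
from $j$ gives \eqref{dist}.

(a) We may truncate the kernel of $J$ at distance $s$. Then $J$ is
antisymmetric and bounded on $L^q$. Along each ray from the origin,
$\vartheta$ is linear with $\pa_\tau\vartheta\ge1$. Hence
$J(\psi e^{in\vartheta})=-i\,{\rm sgn}(n)\psi e^{in\vartheta}$ up to
negligible terms, uniformly in $n\ne0$, whenever $\psi$ is smooth at scale $s$.

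Let $U_1$ and $U_2=\re(ae^{i\vartheta})$ be the best approximations. After a
shift of $\vartheta$, we have $U_1=\lambda\cos\vartheta$ with
$0\le\lambda\ls s^CA_j$, and $|a-\lambda|\ls s^Cd_1$. First,
$$
 \int\chi F(U_2)JU_2=O(s^Cd_1^q).
$$
Indeed, if $|a-\lambda|\le\lambda/2$ on $B(j,4s)$, the integral is negligible
by nonstationary phase, because $F(\cos)\sin$ has mean zero. Otherwise
$|a|\ls s^Cd_1$.

Put $w=u-U_2$. Duhamel's formula in the variable $\vartheta$ for a cutoff of
$w$, together with $L^{q'}_y\subset H^{-1}_y$, gives
$$
 \sup_\vartheta\|1_{B(j,s)}w\|_{L^2_y}\ls s^C(d_2+A_j^p).
$$
We also have $|F'(U_1+\sigma)-F'(U_1)|\ls|U_1|^{p-2}|\sigma|$ for all
$\sigma$, and $|\cos\vartheta|^{p-2}$ is locally integrable. Therefore
\begin{align*}
 \nu(\chi)={}&\int\chi\big(F'(U_1)JU_1\cdot w+F(U_1)Jw\big)\\
 &+O\big(s^CW_j(d_1+A_j^p)(d_2+A_j^p)+s^Cd_1^q\big).
\end{align*}
Write $F(\cos\vartheta)=\sum c_n\cos n\vartheta$, where $n$ is odd and
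$c_n=O(n^{-p-1})$. The integral above equals
$$
 \lambda^p\int\chi\,\Gamma(\vartheta)\,w,\qquad
 \Gamma(\vartheta)=\sum_{n\ge3}(n-1)c_n\sin n\vartheta
 =\sum_{|n|\ge3}\Gamma_ne^{in\vartheta}.
$$
Since $\Gamma$ has no first harmonic, we may replace $w$ by $u$. As
$|\pa\vartheta|\ls s^{1/2}$, a finite Neumann series gives functions $\psi_n$,
uniformly smooth at scale $s$ and supported in $B(j,s)$, with
$$
 (\Box+1)(\psi_ne^{in\vartheta})=\chi e^{in\vartheta}+\text{negligible},
 \qquad\int\psi_n=\frac1{1-n^2}\int\chi .
$$
Let $\psi=\sum\Gamma_n\psi_ne^{in\vartheta}$. Then
$\int\chi\Gamma u=-\int\psi F(u)$. The integral $\int\psi F(U_1)$ is
negligible, since its nonoscillating terms cancel by $\Gamma_{-n}=-\Gamma_n$.
So the linear term is $O(s^CA_j^pW_jd_1)$. Both bounds in (a) follow from
\eqref{dist} and $d_2\le d_1\ls s^CA_j$.

(b) Let $\rho_j^q=\int\phi((X-j)/s)|u|^q$. Then $\|u\|_j\le\rho_j\ls s^CA_j$.
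For a plane wave, $\rho_j$ is constant up to negligible terms. Hence
$|\rho_i-\rho_j|\ls s^C\beta_1(j)$ for adjacent cubes. Let $\psi$ be a cutoff
with Lipschitz constant $O(1/r)$, equal to $1$ on $\Omega$ and supported in
its $r/2$-neighborhood. On each time layer we apply the discrete Sobolev
inequality $\dot H^1\subset\ell^{2d/(d-2)}$ to $\psi\rho^{q/2}$. Since
$d(p-1)>3$, we have $\|\rho^{2(p-1)}\|_{\ell^{d/2}}\ls s^Ca^c$ on the part of
a layer in $\Omega'$. Thus
$$
 \sum\psi^2\rho^{3p-1}\ls s^Ca^c\sum_{\Omega'}
 \big(\psi^2W\beta_1^2+r^{-2}A^q\big).
$$
By the definition of $A_j$, the same bound holds for $\sum\psi^2A^{3p-1}$, up
to $O(r^{-20d})$. The part $WA^{2p}=A^{3p-1}$ of $W\beta_1^2$ can be absorbed.

(c) The first bound follows from \eqref{dist}. Let $\delta_h$ denote a
difference with step $h\le1$ in the direction of a component of $\nabla_b$.
Then
\begin{equation}\label{diff}
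 D_bS_N=k_N*\delta_{c/N},
\end{equation}
where $k_N$ is an $L^1$-normalized Schwartz kernel at scale $1/N$. Also
$|\delta_hF(u)|\ls(|u|+|\delta_hu|)^{p-1}|\delta_hu|$. By \eqref{part}, with
$s$ replaced by a constant, $\delta_hu$ is the sum of a multiplier of order
$0$ applied to $D_bu$ and one of order $-2$ applied to $\delta_hF(u)$,
uniformly in $h$. We estimate in the norm $\sup_i\jb{i-j}^{-n}\|\cdot\|_i$ with
$n$ large. The second term is absorbed because $\sup A_i$ is small. Hence
$\|\delta_hu\|_{j,s/2}\ls s^C\|D_bu\|_{j,s}$, and we sum \eqref{diff} over $N$.
\end{proof}

\subsection*{A weighted estimate for free waves}

Fix a ball of radius $R$, and $\mu$ with $R^{-1/5}\le\mu\le s^{-C}$. The
\emph{height} of a cube $j$ is the dyadic number $\lambda$ with
$\lambda\le W_j<2\lambda$. We call $j$ \emph{$\mu$-dense} if
$$
 \lambda\ge\mu/R\qquad\text{and}\qquad M_\rho(j)\ge\mu^{C_1},\quad
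 \text{where }\rho=\lambda^{-1/2}\mu^{-1}.
$$
The constant $C_1=C_1(d)$ is fixed in the next proof.

\begin{lem}\label{lemDense}
Let $\Omega$ be the set of cubes in the ball which are not $\mu$-dense. Let $f$
be a free wave, and let $f$ and $G$ have spatial frequencies at most
$N\le\mu^{-c}$. If $G$ is supported in a time interval of length $O(R)$, then
$$
 \|f+\cR G\|_{\cY(\Omega)}\ls\mu^c\big(\|f\|_\cH+\|G\|_{L^{q'}}\big).
$$
\end{lem}

\begin{proof}
Let $\Omega_\lambda$ be the union of the cubes of height $\lambda$ in $\Omega$.
By \eqref{Sob}, \eqref{Str} and the Christ-Kiselev lemma \cite{CK} (note
$q'<2$), it suffices to estimate $\lambda\int_{\Omega_\lambda}|f|^2$ for
$\|f\|_\cH=1$. This is $O(\lambda R)$, which settles $\lambda<\mu/R$.

For the other $O(\log R)$ heights put $S=(\lambda\mu)^{-1}$. We have
$A_j^2\gtrsim s^{-C}\lambda^{d/2}$ on $\Omega_\lambda$, so its time slices have
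measure $O(s^C\lambda^{-d/2})$. In the $TT^*$ formulation, by \eqref{disp},
time differences larger than $S$ contribute
$$
 (sN)^C\lambda S^{1-d/2}\lambda^{-d/2}\le(sN)^C\mu .
$$
By finite propagation speed, it remains to estimate the integral over a ball
of radius $S$. We split $f$ into $O(N^C)$ pieces, move each to unit frequency
by a Lorentz transformation, and apply \eqref{CIW}. In the original frame a
tube is covered by $O(N^CS^{1/2})$ balls of radius $S^{1/2}$. If such a ball
meets a cube $j$ of $\Omega_\lambda$, it lies in $B(j,\rho/2)$. By \eqref{Sob}
and Lemma~\ref{lemFrame}(a),
$$
 \sum_{i\in B(j,\rho/2)}A_i^2\ls\rho M_\rho(j)^c+\rho^{-10}\ls\rho\mu^{10},
$$
if $C_1$ is large. So $\Omega_\lambda$ meets the tube in measure
$O((sN)^C\lambda^{-(d+2)/2}\mu^8)$. The resulting bound is
$(sN)^C\mu^{16/(d+2)}$.
\end{proof}

\subsection*{Balls of small mass}

The next lemma says that the distant past has little pointwise effect. This
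use of Duhamel's formula goes back to \cite{MS}.

\begin{lem}\label{lemFar}
Let $\psi$ be a bump function adapted to a ball of radius $1\le r\ls R$ in the
slice $t=t_0$ of the patch. Let $f$ be the free wave with
$f[t_0]=\psi\,u[t_0]$. Then $\|\Pi_{\le N}f(t)\|_{L^\infty}\ls N^CR^{-c}$ for
$t-t_0\sim R$.
\end{lem}

\begin{proof}
By \eqref{disp} we have the bound $N^C(r/R)^{d/2}$. So we may assume
$r\ge R^{1-c}$. Put $U=(u+i\jb\nabla^{-1}u_t)(t_0)$ and $\sigma=t-t_0$.
Duhamel's formula, \eqref{mass} and \eqref{disp} give
$$
 \|\Pi_{\le N}e^{-i\sigma\jb\nabla}U\|_{L^\infty}\ls N^CR^{1-\gamma}.
$$
The corresponding datum for $f$ is $\psi U$, up to a commutator which is
$O(1/r)$ in $L^2$. We write $\psi$ as a superposition of $e^{ix\cdot\xi'}$,
with weight decreasing rapidly in $r|\xi'|$. Moving $e^{ix\cdot\xi'}$ across
the propagator produces the multiplier
$e^{-i\sigma(\jb{\xi+\xi'}-\jb\xi)}$. On the relevant frequencies its kernel
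has $L^1$ norm $O(N^C\jb{R\xi'}^C)$. Altogether we get
$N^C((R/r)^CR^{1-\gamma}+r^{-1})$.
\end{proof}

\begin{lem}\label{lemLight}
Let $M_r(X)\le\mu\le r^{-\sqrt\eps}$, $r\ge s^C$ and $1-|b|\ge1/s$. Put
$\theta=\theta_r(X,b)$ and $B=B(X,cr)$.

{\rm(a)} For each $n$ there is $c_n=c_n(d)>0$ with
$A_j\ls\mu^n+r^{-c_n}$ on $2B$.

{\rm(b)} On $B$ we have $D_bS_Nu=f_N+\cR G_N$, where $f_N$ is free, both terms
have spatial frequencies $O(N)$, and
$\|f_N\|_\cH^2+\|G_N\|_{L^{q'}}^2\ls s^C\theta/N$.

{\rm(c)} $\|D_bS_{\ge N}u\|_{\cY(B)}^2\ls s^C\theta/N$. If
$A_j\le a$ on $2B$ with $r^{-1}\le a\le s^{-C}$, then
$\sum_BA_j^{3p-1}\ls a^c\theta$.
\end{lem}

\begin{proof}
(a) Let $\bar u$ be $u$ cut off to $B(X,r)$. We have
$\|\bar u\|_{L^2}^2\ls r\mu$ and
$\|\bar u\|_{L^2H^1}^2+\|\bar u_{tt}\|_{L^2H^{-1}}^2\ls r$. By interpolation,
$\int\|\bar u[t]\|_\cH^2dt\ls r\mu^{1/2}$. We start from a good time near $X$
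and use \eqref{Str} with a continuity argument in the domain of dependence.
This gives $\|u\|_{L^q(B(X,r/10))}\ls\mu^c$.

Now let $1\le\rho'\le c\rho$ and $\rho\le cr$, and use Duhamel's formula from
the time $c\rho$ before $j$. The free part is bounded by Lemma~\ref{lemFar} at
frequencies below a small power of $\rho$, and by the energy and Sobolev's
inequality above it. We obtain
$$
 \|u\|_{j,\rho'}\ls\rho'^C\rho^{-c}+r^{C\eps}\|u\|_{j,\rho}^p
 \ls\rho'^C\rho^{-c}+\mu^c\|u\|_{j,\rho}.
$$
Take $\rho'$ to be a small power of $\rho$, and iterate $O(n)$ times.

(b) We have $\|\nabla_b\bar u\|_{L^2}^2+\|(\Box+1)\bar u\|_{L^2H^{-1}}^2\ls
r\theta$, because $L^{q'}_x\subset H^{-1}$ and $2p\ge q$. Moreover
$$
 \min(h|\xi+b\omega|,1)\frac{\jb k}{\jb\xi^{1/2}}\ls
 s^Ch^{1/2}\Big(|\xi+b\omega|+\frac{|\omega^2-\jb\xi^2|}{\jb\xi}\Big).
$$
This is clear if $|\omega|\ge2\jb\xi$ or $|k|\ls s^2$, and otherwise it follows
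from \eqref{part}. Hence $\|\delta_h\bar u[t]\|_\cH^2\ls s^Ch\theta$ at some
time near $X$. The difference $\delta_hu$ solves a linear equation whose
potential is $O(\mu^c)$ in $L^{q/(p-1)}$. By \eqref{Str}, near $X$ it has the
form $f+\cR G$ with $\|f\|_\cH^2+\|G\|_{L^{q'}}^2\ls s^Ch\theta$. Now apply
\eqref{diff}.

(c) The first claim follows from (b), \eqref{Str} and H\"older's inequality.
The second follows from the first, on a larger ball, and
Lemma~\ref{lemPW}(b).
\end{proof}

\section{A Priori Estimate}\label{sec5}

We prove Proposition~\ref{main} in five steps. Step 1 treats the region where
the mass is not concentrated at small scales, and needs no smallness of $P$.
The remaining steps treat the concentrations. We fix
$\chi=\phi_\ell*1_I$ and a patch $\cD$.

\medskip
\underline{(Step 1)} \emph{Large scales.}
Let $\kappa=\kappa(d)>0$ be small, and let $r_1\le T^{1/2}$ be large. Take a
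geometric sequence $r_1<r_2<\dots<r_K\sim T$ with large fixed ratio, and set
$H_k=\{M_{r_k}\ge r_k^{-\kappa}\}$. By Lemma~\ref{lemFrame}(a), $H_{k+1}$
contains the $r_k$-neighborhood of $H_k$. Let $\Psi_k$ be smooth at scale
$r_k$, equal to $1$ on $H_k$ and supported in that neighborhood. We claim
\begin{equation}\label{large}
 |\nu(\chi\chi_\cD(1-\Psi_1))|\ls r_1^{-\kappa}m .
\end{equation}

Write $1-\Psi_1=\sum_{k<K}(\Psi_{k+1}-\Psi_k)+(1-\Psi_K)$. Consider the $k$-th
term, and put $r=r_k$ and $s=r^{3\kappa}$. Its support is covered with bounded
overlap by balls $B(X,cr)$ with $M_r(X)\le r^{-\kappa}$. If $k<K$, we can take
$X\in H_{k+2}$, and we put $b=b_{r_{k+2}}(X)$. If $k=K$ we put $b=0$.
Lemma~\ref{lemFrame} gives $1-|b|\ge1/s$ and
\begin{equation}\label{sumth}
 \sum_X\theta_r(X,b)\ls s^Cm .
\end{equation}
Choose $1\ll n_1\ll n_2\ll n_3\ll n_4$, depending only on $d$, and put
$$
 N=s^{n_1},\qquad\mu=s^{-n_2},\qquad s'=s^{n_3}.
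$$
If $\kappa$ is small, Lemma~\ref{lemLight}(a) gives $A_j\ls s^{-n_4}$ on these
balls. In each ball we separate the $s'$-neighborhood of the $\mu$-dense cubes
by a cutoff which is smooth at scale $s'$. We subdivide that part into pieces
of size $s'$, and the rest into pieces of size $s$.

On each piece we replace $\chi$ by its value at the center. The sum of $A_j^2$
within distance $O(s')$ of a hyperboloid is $O(s'm)$, and $\int|\chi'|\le2$.
So the total error is $O(s'^Cs^{-cn_4}m)$.

To the pieces of size $s$ we apply the first bound of Lemma~\ref{lemPW}(a),
with the velocity $b$. Frequencies above $N$, and the term $A_j^p$, are
estimated by Lemma~\ref{lemLight}(c). Frequencies below $N$ are estimated by
Lemmas~\ref{lemLight}(b) and~\ref{lemDense}. By \eqref{sumth}, the total is
$O(s^C(N^{-1}+\mu^c+s^{-cn_4})m)$.

A piece of size $s'$ is near a dense cube, of height
$\lambda\ls s^{-cn_4}$, say. Choose a maximal $\rho$-separated set of dense
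cubes of this height, where $\rho=\lambda^{-1/2}\mu^{-1}\gg s'$. We apply
Lemma~\ref{lemPW}(a) with $s'$ in place of $s$, and with the velocity $b_\rho$
at the nearest chosen cube. By Sobolev's inequality,
$\|D_{b_\rho}u\|_j$ is controlled by the local $L^2$ norm of
$\nabla_{b_\rho}u$. By Lemmas~\ref{lemFrame}(c) and~\ref{lemLight}(c), the
total is at most
$$
 s'^C\Big(\sum_\lambda\lambda\rho\sum\theta_\rho+s^{-cn_4}m\Big)
 \ls s'^C\Big(\sum_\lambda\lambda^{1/2}+s^{-cn_4}\Big)m\ls s'^Cs^{-cn_4}m .
$$
Thus the $k$-th term is $O(r_k^{-\kappa}m)$, and \eqref{large} follows.

We can now prove (i). Fix $r_1$. If $H_1$ meets a patch centered on the ray
through $z$, then the flux of the original energy $E$ through some time slice
of the patch is at least $cr_1^{-2\kappa}\cosh|z|$. So only finitely many
frames can occur. In each of them, apply Lemma~\ref{lemMor} to the original
solution with $R\to\infty$. As in Lemma~\ref{lemFrame}(c), it shows that $H_1$
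is bounded. Hence $H_1$ meets no patch when $T$ is large. Then
$\nu_*\ls r_1^{-\kappa}$ by \eqref{large} and \eqref{patch}. Also
$V_*\ls\sup_j\|u\|_j^{p-1}\ls r_1^{-c\kappa}$ by Lemma~\ref{lemLight}(a).
Since $r_1$ is arbitrary, (i) follows.

\medskip
\underline{(Step 2)} \emph{The velocity field.}
We turn to (ii). By \eqref{patch}, it suffices to prove
\begin{equation}\label{goal}
 |\nu(\chi\chi_\cD)|\ls P^{c_0}\bar P .
\end{equation}
Choose $0<\eta\ll\eta_1\ll1$ and then $n_0\gg1$, depending only on $d$. Put
$$
 s=\ell=P^{-\eta},\quad\mu=P^{\eta_1},\quad r_1=P^{-2/\kappa},\quad
 \bar r=r_1^{20},\quad R_0=\bar r^{\,n_0}.
$$
We write $a\la a'$ for $a\ls\mu^{-C}a'$. There are two cases.

\emph{Case A: $T\le R_0^2$.} We use one ball $\cW$ of radius $R=cT$, called the
window, such that $\frac12\cW$ contains $\supp\chi_\cD$. Let $\Omega$ and
$\Omega'$ be the sets of cubes in $\frac12\cW$ and $\frac34\cW$.

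\emph{Case B: $T>R_0^2$.} By \eqref{large}, the part $1-\Psi_1$ contributes
$O(P^2m)$. By Lemma~\ref{lemFrame}, $\supp\Psi_1$ is covered by $O(r_1^3)$
balls of radius $r_1$, and it is empty unless $m\gtrsim P^2$. We cover it by
the halves of $O(r_1^3)$ windows $\cW$ of radius $R=R_0$, with bounded overlap.
In each window, $\Omega$ is the set of cubes in $\frac12\cW$ within distance
$s$ of $\supp\Psi_1$, and $\Omega'$ is its $\bar r$-neighborhood. Then
\begin{equation}\label{Om}
 \#\Omega'\le\bar r^{\,2d},\qquad
 \bar r^{-2}\sum_{\Omega'}A_j^q\ls r_1^{-17}.
\end{equation}
An error $O(r_1^{-4})$ per window is admissible in \eqref{goal}. If
$M_{CR}\le\mu$ at the center of $\cW$, then Lemma~\ref{lemLight}(a) gives
$A_j\ls\bar r^{-3d}$ on $\cW$ for large $n_0$, and the window can be discarded.
So we assume the contrary.

In both cases we work on $50\cW$. Define
$$
 \varrho_k=\mu^{k-5}\min(R,TP^{1/2}),\qquad \mu_k=C_2^k\mu^{2C_1},\qquad
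 \psi_k=\psi(M_{\varrho_k}^2/\mu_k^2)\qquad(k\ge0),
$$
where $\psi$ is smooth, vanishes exactly on $[0,1]$, and equals $1$ on
$[2,\infty)$. If $C_2$ is large, then $\psi_{k-1}=1$ near $\supp\psi_k$ by
Lemma~\ref{lemFrame}(a). By Lemma~\ref{lemFrame}(b) with $b=x/t$ and
\eqref{patch}, $\psi_k$ vanishes identically once $\varrho_k$ falls below
$\mu^CP^{-1/2}$. We stop at that index, which is bounded independently of $T$
and $P$. Set
$$
 \mathbf b=b^{(-1)}+\sum_{k\ge0}\psi_k\big(b^{(k)}-b^{(k-1)}\big),\qquad
 b^{(-1)}=x/t,\quad b^{(k)}=b_{\varrho_k}.
$$
The \emph{level} of a point is the largest $k$ such that it lies in
$\supp\psi_k$, or $-1$ if there is none. Near a point of level $k\ge0$ we have
$\mathbf b=b^{(k-1)}+\psi_k(b^{(k)}-b^{(k-1)})$. In Case B every level is at
least $1$.

Cover the points of level $k\ge0$ with bounded overlap by balls $B$ of radius
$\varrho=\varrho_k$, centered at such points $X$. To $B$ we attach
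$b=b^{(k-1)}(X)$ and the number $\theta=\theta_{\varrho_{k-1}}(X)$ if $k\ge1$,
or $\theta=P$ if $k=0$. Let $\Sigma$ be the sum of all these $\theta$.
By Lemma~\ref{lemFrame},
\begin{equation}\label{Sig}
 \varrho^{-2}+\frac1\varrho\int_{CB}\big(|\nabla_bu|^2+|u|^q\big)
 \la\theta\la P,\qquad\sum_\cW\Sigma\la mP^{1/2}.
\end{equation}
For the last bound, note that there are $\la T/\varrho_0$ balls of level $0$,
and that $\Sigma=0$ unless $m\ge\mu^C$. At the points of level $k$ in $B$ we
claim
\begin{equation}\label{field}
 |\mathbf b-b|+\varrho|\pa\mathbf b|+\varrho^2|\pa^2\mathbf b|\la\theta^{1/2},
 \qquad\varrho\,|(\pa_t+\mathbf b\cdot\nabla)\mathbf b|\la\theta .
\end{equation}
To see this, let $r$ be one of the scales involved, and put
$\mathbf p=(b_r-b)\jb e_r$ and $\pa_b=\pa_t+b\cdot\nabla$. The first line of
\eqref{flux} gives $|\pa^l\mathbf p|\la\varrho^{-l}\theta^{1/2}$ for $l\le2$.
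By the conservation laws, $\pa_b\jb e_r=-\nabla\cdot\mathbf p$, and
$-\pa_b\mathbf p$ is the divergence of the average of the second line of
\eqref{flux}. Hence $|\pa_b\mathbf p|\la\theta/\varrho$. It follows that
$|\pa_bb_r|\la\theta/\varrho$ and $|\pa_b\psi_k|\la\theta^{1/2}/\varrho$.
For $k=0$ the field $x/t$ satisfies the same bounds as $b_r$, since
$\varrho_0/T\la P^{1/2}$. This proves \eqref{field}. By
Lemma~\ref{lemFrame}(b) we also have, everywhere,
\begin{equation}\label{Hub}
 |\mathbf b-x/t|+|\pa\mathbf b|\la P^{1/2}.
\end{equation}
Finally, put $Z^2=\bar P$ in Case A, and $Z^2=P^{1/2}\Sigma+r_1^{-10}$ in
Case B. Then
\begin{equation}\label{Z}
 \Sigma^2\la P^{1/2}\Sigma\la Z^2,\qquad\sum_\cW Z^2\la\bar P\ls P .
\end{equation}

\medskip
\underline{(Step 3)} \emph{The transversal derivative.}
Set
$$
 \Lambda=P^{-3/4},\qquad\varphi=\jb D^{-1}S_{\le\Lambda}u,\qquad
 w=\nabla_{\mathbf b}\varphi .
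$$
Then $(\Box+1)w=G_1+G_2$, where
\begin{align*}
 G_1&=2\big((\pa_t+\mathbf b\cdot\nabla)\mathbf b\big)\varphi_{tt}
 -2(\nabla_{\mathbf b}\varphi_t\cdot\nabla)\mathbf b+(\Box\mathbf b)\varphi_t,\\
 G_2&=-\nabla_{\mathbf b}\jb D^{-1}S_{\le\Lambda}F(u).
\end{align*}
By \eqref{patch} and \eqref{Hub}, $R^{-1}\|w\|_{H^1(50\cW)}^2$ is $\la\bar P$
in Case A and $\la P$ in Case B. Let $\Omega_{\rm d}$ be the set of
$\mu$-dense cubes, and put
$$
 \sigma_j=\|D_{\mathbf b(j)}u-w\|_{j,20s}+A_j\sup_{B(j,20s)}|\pa\mathbf b|.
$$
We claim that
\begin{equation}\label{three}
 \|G_1\|_{L^1L^2}\la Z,\qquad\|w\|_{\cY(\Omega_{\rm d})}\la Z,\qquad
 \sum W_j\sigma_j^2\la P^{1/4}Z^2 .
\end{equation}

On a ball $B$ of Step 2 we have $\|\varphi_t\|_{H^1(B)}^2\ls\varrho$ and
$\|\nabla_b\varphi\|_{H^1(B)}^2\la\varrho\theta$. By \eqref{Sig} and
\eqref{field}, the points of level $k$ in $B$ contribute $\la\theta$ to
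$\|G_1\|_{L^1L^2}$. These contributions add up to $\Sigma\la Z$. At level $-1$,
which occurs only in Case A, we have $\mathbf b=x/t$. There the first term of
$G_1$ vanishes and the others contribute $\la\bar P^{1/2}$. This proves the
first bound.

Let $j$ be a dense cube. Its scale $\rho$ satisfies
$\rho\le\mu^{-2}R^{1/2}\ll\varrho_0$. By Lemma~\ref{lemFrame}(a), each point of
$j$ has a level $k\ge0$ with $\varrho_k\la\rho$, so that
$W_j\la\varrho_k^{-2}$. The integral of $|w|^2+|\pa w|^2$ over the points of
level $k$ in $B$ is $\la\varrho\theta$. Therefore
$\|w\|_{\cY(\Omega_{\rm d})}^2\la\sum\theta/\varrho\la P^{1/2}\Sigma$.

For the third bound, write
$$
 D_{\mathbf b(j)}u-w=D_{\mathbf b(j)}S_{>\Lambda}u
 +(\mathbf b(j)-\mathbf b)\varphi_t .
$$
The last term, and the second term of $\sigma_j$, contribute
$\la P\sum\theta/\varrho$, with an additional $\bar P/T$ in Case A. This is
$\la PZ^2$. At a point of level $k\ge-1$ we have $M_{\varrho_{k+1}}\le\mu$. We
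cover these points by balls of radius $c\varrho_{k+1}$ and apply
Lemma~\ref{lemLight}(c). We use the velocity $b$ of Step 2 if $k\ge0$, and the
value of $x/t$ at the center if $k=-1$. The corresponding numbers
\eqref{theta} have sum $\la\Sigma$, with an additional $P^{-1/2}\bar P$ in
Case A. This is $\la P^{-1/2}Z^2$. The change from $b$ to $\mathbf b(j)$ is
handled by \eqref{Hub} and the first bound of Lemma~\ref{lemPW}(c). The total
is $\la(\Lambda^{-1}+P)P^{-1/2}Z^2$, which proves \eqref{three}.

\medskip
\underline{(Step 4)} \emph{Linear estimates.}
Write $\cY=\cY(50\cW)$. Let $f$ be a free wave with spatial frequencies at most
$8\Lambda$ and $\|f\|_\cH=1$. We claim that
\begin{gather}
 \|\Pi_Nf\|_\cY\ls s^CN^{-c},\label{L1}\\
 \|f\|_{\cY(50\cW\setminus\Omega_{\rm d})}\ls\mu^c,\label{L2}\\
 \|\Pi_{>N_0}f\|_\cY+\|\nabla_{x/t}\Pi_{\le N_0}f\|_\cY\ls P^c,\label{L3}
\end{gather}
where $N_0=P^{-c}$ is chosen below.

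Let $S_0=P^{-7/8}$. On a ball of radius $S_0$ we have $\sum A_j^q\ls P^{1/8}$.
So on time intervals of length $S_0$, \eqref{L1} follows from H\"older's
inequality, \eqref{Str} and finite propagation speed. It remains to treat, in
the $TT^*$ formulation, time differences of size $S\ge S_0$. The corresponding
operator has norm $O(S/N)$ on $L^2$. Its kernel is $O((N/S)^{d/2})$, and it is
negligible unless $\big||x|-|t|\big|\ls S/N^2+s$. The density $e$ is bounded by
a constant times $\pi$ plus the flux density through a light cone. Hence on any
translate of this shell
$$
 \sum A_j^2\ls\Xi:=S/N^2+s+SP .
$$
By Schur's test, the operator with the weight $A_j$ on both sides maps
$\ell^2L^1$ to $\ell^2L^\infty$ with norm $O((N/S)^{d/2}\Xi)$. Here $\ell^2$
refers to the lattice, and the inner norm to the unit cubes. We interpolate
with parameter $a=(p-1)/2$, and note that $2/(1-a)\ge q$. With the weight
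$W_j^{1/2}$ on both sides, the norm from $\ell^2L^{q'}$ to $\ell^2L^q$ is then
at most a constant times
$$
 (S/N)^{1-a}\big((N/S)^{d/2}\Xi\big)^a\ls s^C(N\Xi/S)^a\ls s^CN^{-c}.
$$
This proves \eqref{L1}. Together with Lemma~\ref{lemDense}, it gives
\eqref{L2}.

For \eqref{L3}, let $\mu_*=P^c$ with small $c$, and let $N_0$ be a small power
of $1/\mu_*$. These exponents do not depend on $\eta_1$ or $\eta$. By
\eqref{L1} and Lemma~\ref{lemDense}, we need only consider $f=\Pi_{\le N_0}f$
on the $\mu_*$-dense cubes of a given height $\lambda\ls P^{(p-1)/q}$. Cover
them by balls $B$ of radius $2\rho$ with $\rho$-separated dense centers, where
$\rho=\lambda^{-1/2}\mu_*^{-1}$. Note that $\rho/T\ls\mu_*^{-2}P^{1/2}$. We
have $\int_Bu_t^2\gtrsim\mu_*^C\rho$ and
$$
 u_t(X)\nabla_bf(X')=f_t(X')\nabla_bu(X)+O(|\pa u(X)\wedge\pa f(X')|).
$$
Take for $b$ the value of $x/t$ at the center. By \eqref{patch} and
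Lemma~\ref{lemMor} with $\tilde u=f$,
$$
 \lambda\sum_B\int_B|\nabla_{x/t}f|^2\ls
 \mu_*^{-C}\Big(\lambda\rho+P\lambda\sum_B\int_Bf_t^2\Big)
 \ls\mu_*^{-C}(\lambda^{1/2}+P).
$$
In the last step we used the endpoint Strichartz estimate, and the fact that a
time slice meets only $O(\mu_*^{-C})$ of the balls. The same bound holds for
$\pa f$, and \eqref{L3} follows from \eqref{Sob}.

Put $\cK=\cR\Pi_{\le4\Lambda}$ and
$\|G\|_{\cY'}^2=\sum W_j^{-1}\|G\|_{L^{q'}(j)}^2$. If $G$ is supported in
$50\cW$, then $\cK G$ is $O(s^C\|G\|_{\cY'+L^1L^2})$ in $\cY$, $L^q$ and
$L^\infty\cH$ over the window. It also satisfies \eqref{L2} and \eqref{L3} with
this additional factor. Indeed, decompose the region $t'<t$ in Duhamel's
formula into $O(\log R)$ generations of dyadic squares, and unit squares on
the diagonal. On an off-diagonal square we combine the free estimates with the
dual of \eqref{L1}. On the diagonal we use \eqref{Str} and finite propagation
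speed, which gains the factor $\sup W_j^{1/2}\ls P^c$ in the weighted norms.

\medskip
\underline{(Step 5)} \emph{Conclusion.}
Let $(t_\cW,x_\cW)$ be the center of $\cW$. Take a cutoff $\zeta$ at scale $R$,
supported in $40\cW$, which equals $\zeta_1(t)$ on $30\cW$. Here $\zeta_1$
rises from $0$ to $1$ for $-5R\le t-t_\cW\le-4R$. Put $G_0=[\Box,\zeta]w$. Its
$L^1L^2$ norm is $\la Z$ in Case A and $\la P^{1/2}$ in Case B.

Lemma~\ref{lemPW}(c) gives
$\|G_2\|_{L^{q'}(j)}\ls s^CW_j(\|w\|_{j,s}+\sigma_j)$. We multiply by $\zeta$,
which varies by $O(s/R)$ over the distance $s$, and separate the dense cubes.
By \eqref{three} and the Hahn-Banach theorem, applied on each cube, we can
write $\zeta G_2=\cB(\zeta w)+G_3$. Here $\|G_3\|_{\cY'}\la Z$, and $\cB$ is a
linear operator with
$$
 \|\cB f\|_{L^{q'}(j)}\ls s^CW_j
 \sum_{|i-j|\le2s,\ i\notin\Omega_{\rm d}}\|f\|_i .
$$
By \eqref{L2}, $\cB\cK$ has norm $O(s^C\mu^c)$ from $\cY'+L^1L^2$ to $\cY'$.
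This is $O(\mu^c)$ because $\eta\ll\eta_1$. Since $\mathbf b$ is smooth at
scale $\mu^CP^{-1/2}$, we have $\zeta w=\Pi_{\le4\Lambda}\zeta w$ up to a
negligible term. The Neumann series therefore gives $\zeta w=w'+w''$, where
$$
 w'=\cK\sum_{k\ge0}(\cB\cK)^k(\zeta G_1+G_3),\qquad
 w''=\sum_{k\ge0}f_k,\quad f_k=(\cK\cB)^k\cK G_0 .
$$
Thus $w'=\cK G$ with $\|G\|_{\cY'+L^1L^2}\la Z$. In Case A the same is true of
$w''$, and we include it in $w'$. In Case B we claim that
\begin{equation}\label{tiny}
 \|w''\|_j\ls\bar r^{-3d}\qquad(j\in\cW).
\end{equation}

Choose $n$, independent of $n_0$, so that the terms with $k>n$ satisfy
\eqref{tiny}. For $k\le n$, let $a_k$ be the supremum of $\|f_k\|_j$ over the
truncated cone
$$
 t-t_\cW\ge-3R+kR/n,\qquad|x-x_\cW|+t-t_\cW\le5R-kR/n .
$$
On the first cone, $f_0$ is an average of free waves with data $w[t_0]$, where
$t_0\in\supp\zeta_1'$. We may cut these data off at scale $R$. We have
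$$
 w[t_0]=(\nabla\varphi)[t_0]+\mathbf b\,\varphi_t[t_0]+(0,\mathbf b_t\varphi_t).
$$
At a fixed time, $\supp\psi_k$ is covered by $\la1$ balls of radius
$\varrho_k$. So the cut-off $\mathbf b(t_0)$ is a sum of $\la1$ bump functions,
of various radii $r\ls R$. Moreover $\pa\varphi$ is an average of translates
of $u$, of total weight $O(\Lambda^C)$. Hence Lemma~\ref{lemFar} applies to the
first two terms. By \eqref{disp}, each piece of the third contributes
$P^{-C}\min(r^{-1},(r/R)^{d/2})$. Thus $a_0\ls P^{-C}R^{-c}$.

Next, $\cB f_k$ is $O(P^{-C})$ in $\ell^{2/p}L^{q'}$ on each time layer, by
H\"older's inequality. We split Duhamel's formula at the time lag $S$ and use
\eqref{disp} for the distant part. This gives
$$
 a_{k+1}\ls P^{-C}\big(S^Ca_k+S^{1-\gamma}\big),\qquad s\le S\le R/(2n).
$$
By induction, $a_k\ls P^{-C_k'}R^{-c_k'}$ with positive exponents depending
only on $d$ and $k$. Taking $n_0$ large, we obtain \eqref{tiny}.

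Now define $\beta_1(j)$ and $\beta_2(j)$ with $b=\mathbf b(j)$. By \eqref{Om}
and \eqref{tiny}, $w''$ contributes $O(PZ^2)$ to each of the following sums.
From \eqref{three} and Step 4 we get
$\sum_{\Omega'}W_j\|D_bu\|_{j,10s}^2\la Z^2$. Lemma~\ref{lemPW}(b) then gives
$\sum_\Omega A_j^{3p-1}\la P^cZ^2$. By \eqref{Hub},
$$
 \|D_bw'\|_{j,10s}\la\|\Pi_{>N_0}w'\|_{j,20s}
 +\|\nabla_{x/t}\Pi_{\le N_0}w'\|_{j,20s}+P^{1/2}\|w'\|_{j,20s},
$$
so \eqref{L3} applies to $\beta_2$. Finally
$\|w'\|_{L^q}^q\la Z^q\la P^cZ^2$, while $\sigma_j^q\ls s^CW_j\sigma_j^2$ and
$pq\ge3p-1$. Altogether,
$$
 \sum_\Omega W_j\beta_1^2\la Z^2,\qquad
 \sum_\Omega\big(W_j\beta_2^2+\beta_1^q\big)\la P^cZ^2 .
$$
We split $\chi\chi_\cD$ in Case A, or $\chi\chi_\cD\Psi_1$ in Case B, into
pieces of size $s$. The second bound of Lemma~\ref{lemPW}(a), the
Cauchy-Schwarz inequality and \eqref{Z} give a total of
$O(\mu^{-C}P^c\bar P)$. These exponents $C$ and $c$ depend only on $d$. Hence
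\eqref{goal} holds if $\eta_1$ is small, with a $c_0$ independent of $\eta$. We
take $c_0\le p/q-1/2$ and $\eta<c_0/2$. All exponents have now been fixed in
terms of $d$, and this determines $\eps_d$. Proposition~\ref{main} is proved.
\qed

\section{Proof of the Theorems}\label{sec6}

We begin with Theorem~\ref{thm1}. Fix $0\ne\zeta_0\in C_0^\infty(1,2)$, put
$\zeta=\zeta_0(\tau/T)$, and define
$$
 y(T)=\int\zeta^2(\cE-\cN)\,d\tau .
$$
By \eqref{mono},
$y'(T)=T^{-1}\int\zeta^2(\cE-\cN-2K-\gamma V-\tau\cN')\,d\tau$. Convolving the
weights with $\phi_\ell$ costs $O(\ell^2/T^2)=O(\delta)$. Since $\gamma>1$,
Lemma~\ref{lemN} gives the approximate pseudo-conformal law
\begin{equation}\label{pc}
 y'(T)+\frac cT\int\zeta^2\big(V+\|L_\tau^{1/2}\alpha\|^2\big)d\tau
 \le C(\nu_*+\delta),\qquad
 \frac{y(T)}T=\frac1T\int\zeta^2Q\,d\tau+O(\delta).
\end{equation}
Moreover $\phi_\ell*(\cE-\cN)$ is nonincreasing on $[T,2T]$ up to
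$O(\nu_*+\delta)$. Hence
\begin{equation}\label{sup}
 \ell^{-1}\int_{2T}^{2T+1}Q\,d\tau\le C\big(y(T)/T+C\nu_*+C\delta\big).
\end{equation}

First fix $\ell$. By \eqref{mono}, $T^{-1}\int\zeta^2(K+V)\to0$.
Lemma~\ref{lemN}(c), Proposition~\ref{main}(i) and \eqref{sup} then show that
$\limsup P(T)\ls\ell^{1-n}$. Since $\ell$ is arbitrary, $P(T)\to0$.

Now let $\sigma=1/(1+2\eta)$, take $T_0$ large, and set
$$
 P_*(T)=\sup_{T'\ge T_0}\min\big(1,(T'/T)^\sigma\big)P(T').
$$
This function decreases to $0$, and $T^\sigma P_*(T)$ is nondecreasing. In
particular $T^{-1}\ls P_*^{1+2\eta}$. We use $P=P_*(T)$, $\ell=P^{-\eta}$ and a
large $n$. By Proposition~\ref{main}(ii), $\nu_*+\delta\ls P_*^{1+c_0}$. Since
$\sigma(1+3\eta/2)<1$, \eqref{pc} yields
$$
 y(T)\le C+C\int_{T_0}^TP_*^{1+3\eta/2}\,dT'\le CT\,P_*(T)^{1+3\eta/2}.
$$
By \eqref{sup}, $P(T)\ls P_*(T)^{1+\eta/2}$. Thus $P(T)\le\frac12P_*(T)$ for
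$T\ge T_1$, say. The values $T'\ge T_1$ then contribute at most
$\frac12P_*(T)$ to the supremum which defines $P_*(T)$. Therefore
$P_*(T)\ls T^{-\sigma}$.

As $\sigma(1+c_0)>1$, the error $\nu_*+\delta$ is integrable in $T$, and $y$ is
bounded from below. Integrating \eqref{pc}, we conclude that
\begin{equation}\label{decay}
 \int^\infty\big(V+\|L_\tau^{1/2}\alpha\|^2\big)d\tau<\infty,\qquad
 \int_T^{2T}Q\,d\tau\ls1 .
\end{equation}
We have $q\int V\,d\tau=\iint|u|^q\,dx\,dt$, and the part of $\supp u$ where
$\tau$ is bounded is compact. This proves Theorem~\ref{thm1}.

\medskip
We turn to Theorem~\ref{thm2}. We first show that $\alpha(\tau)$ converges in
$L^2(\Hyp)$, following the argument of \cite{TY}. The functions
$v-\re(\alpha e^{i\tau})$, $v'+\im(\alpha e^{i\tau})$ and $e^{i\tau}\alpha'$ are
obtained from $g$ by bounded multipliers with rapidly decreasing kernels. Since
$P(T)\to0$, they tend to $0$ in $L^2([\tau,\tau+1]\times\Hyp)$. Hence
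$\frac12\|\alpha(\tau)\|^2\to\lim\cE$.

By the equation, $\alpha'$ is the convolution of
$e^{-i\tau}(L_\tau v+\tau^{-\gamma}F(v))$ with a Schwartz function. We use
H\"older's inequality and \eqref{decay} on dyadic intervals. Since $\gamma>1$,
we get
\begin{align*}
 \int_{\tau_1}^\infty|\jb{\alpha'(\tau),\alpha(\tau_1)}|\,d\tau
 \ls{}&\big(\tau_1\|L_{\tau_1}^{1/2}\alpha(\tau_1)\|^2\big)^{1/2}\\
 &+\big(\tau_1^{1-\gamma}\|\alpha(\tau_1)\|_{L^q}^q\big)^{1/q}+\tau_1^{-1}.
\end{align*}
By \eqref{decay} and Minkowski's inequality, the right-hand side tends to $0$
along a sequence $\tau_1\to\infty$. As $\|\alpha\|$ converges, it follows that
$\sup_{\tau\ge\tau_1}\|\alpha(\tau)-\alpha(\tau_1)\|\to0$ along this sequence.
So $\alpha(\tau)\to\alpha_+$ in $L^2(\Hyp)$.

Next we show that no energy is lost at the light cone:
\begin{equation}\label{En}
 E=\frac12\int_{\Hyp}\cosh|z|\,|\alpha_+|^2\,dz .
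\end{equation}
On a compact set of $z$, the averaged flux of $E$ through the hyperboloids
converges to the corresponding part of this integral. So we have to show that
the flux through $\{|z|\ge\rho\}$ is small for large $\rho$ and $\tau$.

Fix a large $a$. The flux through light cones shows that $u\in L^2\cap L^q$ on
the region $\{t-|x|\le a\}$. Hence $F'(u)\in L^{(d+2)/2}$ there. In this
region, $\pa u$ agrees with the solution of the linear equation whose potential
is $F'(u)$ extended by zero. That solution scatters in $\cH$, by the Strichartz
estimate in $L^{2+4/d}$. Free waves leave the region, so the $L^2$ norm of
$\pa u(t)$ on $\{t-|x|\le a\}$ tends to $0$. The energy in this set is
nonincreasing in $t$, and therefore it tends to $0$ as well. Consequently, the
flux through $\{|z|\ge\rho\}$ at $\tau\sim ae^\rho$ tends to $0$ as
$\rho\to\infty$, for every fixed $a$.

To pass to larger $\tau$, we test the energy identity with a smooth cutoff in
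$|z|-\rho$ and a cutoff in $\tau$ which is smooth on dyadic intervals. Let
$\nabla^\top$ be the gradient along the hyperboloids. The lateral flux density
is
$$
 \pm\sinh|z|\;\mathcal L
 +O\big(e^\rho(|\pa_\tau u||\nabla^\top u|+|\nabla^\top u|^2)\big),
$$
and it is multiplied by $O(1/\tau)$. Conservation of $E$ gives
$\int e^{|z|}v^2dz\ls1$. We use $\mathcal L=\frac14\Box u^2+\varpi$ and
integrate by parts, both in the first term and to bound the averages of
$(\pa_\tau u)^2$. By \eqref{decay}, the interval $\tau\sim T\ge ae^\rho$
contributes $O((e^\rho/T)^{1/2})$. The sum over dyadic $T$ is $O(a^{-1/2})$.
Letting $\rho\to\infty$ and then $a\to\infty$, we obtain \eqref{En}.

Finally, let $\beta\in C_0^\infty(\Hyp)$. By stationary phase (see Section~7.2
of \cite{Ho}), there is a real free wave $f_\beta$, with Fourier data in
$C_0^\infty$, such that $\tau^{d/2}f_\beta=\re(\beta e^{i\tau})+O(1/\tau)$. This
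expansion can be differentiated, and $f_\beta$ decreases rapidly away from the
cone over $\supp\beta$. The energy of $f_\beta$ is
$\frac12\int\cosh|z|\,|\beta|^2$. The mixed energy current of $u$ and $f_\beta$
has divergence $-F(u)\pa_tf_\beta$. This is integrable, because its $L^1_x$
norm is $O(t^{-\gamma})$. Hence the mixed energy has the same limit on time
slices as on hyperboloids, namely
$\re\int\cosh|z|\,\alpha_+\bar\beta$. With \eqref{En}, we get
$$
 \limsup_{t\to\infty}\|u[t]-f_\beta[t]\|_{H^1\times L^2}^2
 \le\int\cosh|z|\,|\alpha_+-\beta|^2\,dz .
$$
Let $\beta\to\alpha_+$ in this weighted norm. Then $f_\beta$ converges in the
energy space to a free wave $u_+$, and $u[t]-u_+[t]\to0$ in $H^1\times L^2$.
Theorem~\ref{thm2} is proved.
\qed

\begin{thebibliography}{99}

\bibitem{Br} P.~Brenner, \emph{On scattering and everywhere defined scattering
operators for nonlinear Klein-Gordon equations}, J. Differential Equations
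{\bf 56} (1985), 310--344.

\bibitem{BGTV} N.~Burq, V.~Georgiev, N.~Tzvetkov and N.~Visciglia,
\emph{$H^1$ scattering for mass-subcritical NLS with short-range nonlinearity
and initial data in $\Sigma$}, arXiv:2111.07802.

\bibitem{CIW} A.~Carbery, M.~Iliopoulou and H.~Wang, \emph{Some sharp
inequalities of Mizohata--Takeuchi-type}, Rev. Mat. Iberoam. {\bf 40} (2024);
arXiv:2302.11877.

\bibitem{CGM} X.~Cheng, Z.~Guo and S.~Masaki, \emph{Scattering for the
mass-critical nonlinear Klein-Gordon equations in three and higher
dimensions}, arXiv:2003.01468.

\bibitem{CK} M.~Christ and A.~Kiselev, \emph{Maximal functions associated to
filtrations}, J. Funct. Anal. {\bf 179} (2001), 409--425.

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao,
\emph{Global existence and scattering for rough solutions of a nonlinear
Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. {\bf 57} (2004),
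987--1014.

\bibitem{De} J.-M.~Delort, \emph{Existence globale et comportement asymptotique
pour l'\'equation de Klein-Gordon quasi lin\'eaire \`a donn\'ees petites en
dimension 1}, Ann. Sci. \'Ecole Norm. Sup. {\bf 34} (2001), 1--61.

\bibitem{Do} B.~Dodson, \emph{Global well-posedness and scattering for the
defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d\ge3$},
J. Amer. Math. Soc. {\bf 25} (2012), 429--463.

\bibitem{GV1} J.~Ginibre and G.~Velo, \emph{On a class of nonlinear
Schr\"odinger equations. II. Scattering theory, general case}, J. Funct. Anal.
{\bf 32} (1979), 33--71.

\bibitem{GV2} J.~Ginibre and G.~Velo, \emph{The global Cauchy problem for the
non linear Klein-Gordon equation}, Math. Z. {\bf 189} (1985), 487--505.

\bibitem{GV3} J.~Ginibre and G.~Velo, \emph{Time decay of finite energy
solutions of the non linear Klein-Gordon and Schr\"odinger equations}, Ann.
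Inst. H. Poincar\'e Phys. Th\'eor. {\bf 43} (1985), 399--442.

\bibitem{Gl} R.~T.~Glassey, \emph{On the asymptotic behavior of nonlinear wave
equations}, Trans. Amer. Math. Soc. {\bf 182} (1973), 187--200.

\bibitem{HN1} N.~Hayashi and P.~I.~Naumkin, \emph{Scattering operator for
nonlinear Klein-Gordon equations in higher space dimensions}, J. Differential
Equations {\bf 244} (2008), 188--199.

\bibitem{HN2} N.~Hayashi and P.~I.~Naumkin, \emph{Scattering operator for
nonlinear Klein-Gordon equations}, Commun. Contemp. Math. {\bf 11} (2009),
771--781.

\bibitem{Ho} L.~H\"ormander, \emph{Lectures on Nonlinear Hyperbolic
Differential Equations}, Springer, 1997.

\bibitem{KT} M.~Keel and T.~Tao, \emph{Endpoint Strichartz estimates}, Amer. J.
Math. {\bf 120} (1998), 955--980.

\bibitem{KSV} R.~Killip, B.~Stovall and M.~Visan, \emph{Scattering for the cubic
Klein-Gordon equation in two space dimensions}, Trans. Amer. Math. Soc.
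{\bf 364} (2012), 1571--1631.

\bibitem{Kl} S.~Klainerman, \emph{Global existence of small amplitude solutions
to nonlinear Klein-Gordon equations in four space-time dimensions}, Comm. Pure
Appl. Math. {\bf 38} (1985), 631--641.

\bibitem{MS} C.~S.~Morawetz and W.~A.~Strauss, \emph{Decay and scattering of
solutions of a nonlinear relativistic wave equation}, Comm. Pure Appl. Math.
{\bf 25} (1972), 1--31.

\bibitem{Na} K.~Nakanishi, \emph{Energy scattering for nonlinear Klein-Gordon
and Schr\"odinger equations in spatial dimensions 1 and 2}, J. Funct. Anal.
{\bf 169} (1999), 201--225.

\bibitem{Sa} H.~Sasaki, \emph{Small data scattering for the three-dimensional
nonlinear Klein-Gordon equation with power $5/3<p\le9/5$}, arXiv:2612.33908.

\bibitem{St} W.~A.~Strauss, \emph{Nonlinear scattering theory at low energy},
J. Funct. Anal. {\bf 41} (1981), 110--133.

\bibitem{TY} Y.~Tsutsumi and K.~Yajima, \emph{The asymptotic behavior of
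nonlinear Schr\"odinger equations}, Bull. Amer. Math. Soc. {\bf 11} (1984),
186--188.

\end{thebibliography}
\end{document}
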